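# On the replica solution of translation invariant glassy systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the replica solution is exact at every temperature for a class of translation invariant Ising Hamiltonians. They consist of a generic translation invariant $p$-spin interaction, with $p$ even and large, and a fixed term that penalizes autocorrelations. Their free energy equals that of the disordered $p$-spin model, also where replica symmetry is broken. For generic mixtures of interactions, the overlaps modulo translations are ultrametric and have the Parisi distribution. For almost every fixed choice of the couplings the system is stochastically stable in the Cesàro sense, and at low temperature the average over sizes cannot be omitted.

## I. INTRODUCTION

A glass has a translation invariant Hamiltonian, while a spin glass has couplings that change from site to site. In his review [1] Parisi argues that the replica method applies to both. He makes two specific proposals:

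- a homogeneous Hamiltonian $H$ and a suitable disordered partner $H_Q$ should have the same free energy at all temperatures;
- a homogeneous system may be stochastically stable after an average over its size $N$.

The evidence for these proposals is of three kinds.

- High temperature expansions, replica computations and dynamical equations relate several deterministic models to disordered ones [2, 3, 4]. These arguments are not rigorous.
- The closest rigorous result is that of Fan, Misiakiewicz, Wang and Wen [5]. Delocalized deterministic coupling matrices, such as the sine matrix, have the free energy of their disordered partners when $\beta$ times their norm is less than $1/2$. This is inside the replica symmetric phase.
- The Parisi formula [6] extends to non-Gaussian and to weakly correlated couplings [7]. In those models the sites remain inequivalent.

Here we prove both proposals for Hamiltonians in which all sites are exactly equivalent. To our knowledge this is the first such comparison that covers the whole glass phase. Our coupling constants are generic: they are drawn once and then repeated at every site. They are not given by a closed formula, so the particular models of [2] are not covered.

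In section II we define the systems and state the results. In section III we estimate the cost of an overlap between one replica and a translate of another. In section IV we compute the free energy, and in section V we derive ultrametricity and stochastic stability. Section VI contains the conclusions.

## II. TRANSLATION INVARIANT SYSTEMS

The sites form a finite abelian group $\Gamma$ of order $N$, for example a ring or a $d$-dimensional torus. On $\Sigma=\{-1,1\}^\Gamma$ we define translations and shifted overlaps by

$$
(T_u\sigma)_i=\sigma_{i+u},\qquad R_u(\sigma,\tau)=\frac1N\sum_i\sigma_i\tau_{i+u}.
$$

We call a function $\xi(x)=\sum_p\gamma_p^2x^p$ *admissible* if it contains only even powers $p\ge12$ and

$$
\sum_p2^p\gamma_p^2<\infty,\qquad \tfrac12<\xi(1)<2,\qquad \xi(0.9)<10^{-9}.
$$

The pure model $\xi(x)=x^p$ is admissible for every even $p\ge200$. An admissible $\xi$ is *generic* if $\sum_{p:\gamma_p\neq0}1/p=\infty$.

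With independent standard Gaussian variables $J$, put

$$
U_Q(\sigma)=\sum_p\frac{\gamma_p}{N^{(p-1)/2}}\sum_{i_1,\dots,i_p}J_{i_1\dots i_p}\sigma_{i_1}\cdots\sigma_{i_p},
\qquad
U(\sigma)=\frac1{\sqrt N}\sum_{u}U_Q(T_u\sigma).
$$

Their covariances are $N\xi(R_0)$ and $N\sum_u\xi(R_u)$. The two systems to be compared are

$$
H_Q=-U_Q,\qquad H=-U+3NA,\qquad\text{where } A(\sigma)=\sum_{u\ne0}R_u(\sigma,\sigma)^4. \tag{1}
$$

For every value of the couplings, $H(T_u\sigma)=H(\sigma)$.

The term $A$ is a quartic version of the low autocorrelation energy studied in [2, 3], and it prevents crystallization. Some such term is needed. Indeed $U(1,\dots,1)$ has variance $N^2\xi(1)$, so without $A$ the energy density of this one configuration would fall below any given constant with probability bounded away from zero.

Let $Z$ and $Z_Q$ be the partition functions, and let $f_N(\beta)=N^{-1}\mathbb E\log Z_Q$. We use three known results.

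**(P1)** [6, 8] The function $f_N(\beta)$ converges to

$$
\mathcal P(\beta,\xi)=\min_\mu\Big\{\phi(0,0)-\frac{\beta^2}2\int_0^1q\,\xi''(q)\,x(q)\,dq\Big\}.
$$

Here $\mu$ is a probability measure on $[0,1]$, $x(q)=\mu([0,q])$, and $\phi$ solves $\partial_q\phi=-\frac12\beta^2\xi''(\phi_{yy}+x\phi_y^2)$ with $\phi(1,y)=\log2\cosh y$. The minimizer is unique. From now on $\mu$ denotes this minimizer, and $\mu_p=\int q^p\,d\mu$.

**(P2)** [9] $\mathcal P$ is differentiable in each $\gamma_p$, with derivative $\beta^2\gamma_p(1-\mu_p)$.

**(P3)** [10] Let $(Q_{ll'})$ be an infinite random array with entries in $[0,1]$, whose law is invariant under finite permutations of the labels. Suppose that some entrywise power of it is positive semidefinite. Suppose also that it satisfies the Ghirlanda–Guerra identities

$$
n\,\mathbb E\,h\,\psi(Q_{1,n+1})=\mathbb E h\int\psi\,d\mu+\sum_{l=2}^n\mathbb E\,h\,\psi(Q_{1l}) \tag{2}
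$$

for all $n$, all continuous $\psi$, and all bounded functions $h$ of the entries with labels at most $n$. Then the array is ultrametric, and off the diagonal it has the law of the overlaps of the Ruelle cascade with order parameter $\mu$.

Our first result is the equality of the free energies. Limits are taken along any sequence of groups of increasing order.

**Theorem 1.** *Let $\xi$ be admissible. For every $\beta>0$,*

$$
N^{-1}\log Z\longrightarrow\mathcal P(\beta,\xi)
$$

*in $L^1$ and almost surely, and each fixed deviation has probability exponentially small in $N$. The ground state energy densities of $H$ and $H_Q$ also have the same limit.*

Translates of a configuration have equal weight, so the natural overlap is

$$
Q(\sigma,\tau)=\max_u|R_u(\sigma,\tau)|.
$$

Let $Q'$ be the second largest of the $N$ numbers $|R_u(\sigma,\tau)|$. Brackets denote the Gibbs average over independent replicas.

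**Theorem 2.** *Let $\xi$ be admissible and $\beta>0$. The Gibbs measure of $H$ has the following properties.*

*(a) It is amorphous: for each $\delta>0$, $\mathbb E\langle\mathbf 1_{A>\delta}\rangle$ is exponentially small in $N$.*

*(b) Two replicas overlap at no more than one relative shift: $\mathbb E\langle Q'\rangle\to0$.*

*(c) If $\gamma_p\ne0$, then $\mathbb E\langle Q^p\rangle\to\mu_p$, and (2) holds in the limit for $\psi(q)=q^p$.*

*(d) If $\xi$ is generic, the array $Q(\sigma^l,\sigma^{l'})$, $l\neq l'$, converges in law to that of the Ruelle cascade with order parameter $\mu$. In particular it is asymptotically ultrametric.*

These statements include broken replica symmetry. For $\beta^2\xi(1)>2\log2$, the random energy bound $\mathcal P\le\beta\sqrt{2\xi(1)\log2}$ excludes $\mu=\delta_0$. Since $0$ belongs to the support of $\mu$ [11], $\mu$ is then not a point mass. The number of levels of replica symmetry breaking diverges as $\beta\to\infty$ [12].

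Finally we freeze the couplings. Take $\Gamma=\mathbb Z/N\mathbb Z$, draw the couplings independently for different $N$, and regard $(H_N)$ as a fixed sequence of Hamiltonians. Choose $p$ with $\gamma_p\ne0$, and let $H_R$ be an independent translation invariant $p$-spin interaction, with covariance $N\sum_uR_u^p$. Put

$$
\varphi_N(\varepsilon)=\frac1N\,\mathbb E_R\log\sum_\sigma e^{-\beta(H_N+\sqrt\varepsilon H_R)},
$$

where only $H_R$ is averaged. Stochastic stability, as defined in [1], requires that the derivative in $\varepsilon$ commute with the thermodynamic limit.

**Theorem 3.** *Fix an admissible $\xi$ and $\beta>0$. For almost every sequence $(H_N)$, the limit $\varphi(\varepsilon)=\lim_N\varphi_N(\varepsilon)$ exists and is differentiable for small $\varepsilon\ge0$, and*

$$
\lim_{M\to\infty}\frac1M\sum_{N\le M}\varphi_N'(0)=\varphi'(0)=\frac{\beta^2}2(1-\mu_p).
$$

*If $\xi$ is generic, the Cesàro means of the Gibbs laws of the overlap array converge to the cascade law. If moreover $\mu$ is not a point mass, the sequence $\varphi_N'(0)$ itself does not converge.*

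## III. COUPLED REPLICAS

The covariances of $U$ and $U_Q$ differ by the terms $\xi(R_u)$ with $u\ne0$. We must show that two replicas cannot profit from these terms. The idea is that a shifted overlap of size $b$ costs a free energy of order $b^4$, while the additional covariance yields at most a quantity of order $\sqrt{\xi(b)}$. Overlaps close to one need a separate argument, which is provided by chaos.

For a centered Gaussian process $X$ on a finite set $S$, write

$$
\Phi(X;S)=\frac1N\,\mathbb E\log\sum_{a\in S}e^{\beta X(a)}.
$$

The symbol $o(1)$ denotes a quantity that vanishes as $N\to\infty$ at fixed $\beta$ and $\xi$, uniformly in the shifts, overlap values, correlation parameters and sets involved.

We recall two standard facts [10]. Both remain true with fixed positive weights in the sum.

*Interpolation.* If $X,Y$ are independent and $D=\operatorname{Cov}X-\operatorname{Cov}Y$, then

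$$
\frac d{dt}\Phi\big(\sqrt t\,X+\sqrt{1-t}\,Y;S\big)=\frac{\beta^2}{2N}\,\mathbb E\big\langle D(a,a)-D(a,a')\big\rangle_t. \tag{3}
$$

Symmetrizing in $a,a'$ gives the Sudakov–Fernique comparison: if $\mathbb E(X(a)-X(a'))^2\le\mathbb E(Y(a)-Y(a'))^2$ for all $a,a'$, then $\Phi(X;S)\le\Phi(Y;S)$.

*Concentration.* If the variances are at most $CN$, then $N^{-1}\log\sum e^{\beta X}$ deviates from its mean by $y$ with probability at most $2e^{-Ny^2/(2\beta^2C)}$. This has two consequences.

- **(C1)** The value of $\Phi$ on a union of polynomially many sets is at most the largest of its values on these sets, plus $o(1)$.
- **(C2)** If $S'\subset S$ and $\Phi(X;S')\le\Phi(X;S)-y$ for a fixed $y>0$, then the mean Gibbs weight of $S'$ in $S$ is exponentially small.

We first bound the gain produced by additional positive covariance.

**Lemma 1.** *Let $|S|\le4^N$. If all entries of $D=\operatorname{Cov}X-\operatorname{Cov}Y$ are nonnegative and $D(a,a)\le\nu N$, then $\Phi(X;S)\le\Phi(Y;S)+2\beta\sqrt\nu$.*

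*Proof.* Let $z_a$ be independent standard Gaussians. The increments of $X$ are dominated by those of $Y(a)+\sqrt{\nu N}z_a$, and $\mathbb E\max_a z_a\le\sqrt{2N\log4}\le2\sqrt N$. ∎

Let $U^1,U^2$ be jointly Gaussian copies of $U_Q$ with $\mathbb E\,U^1(\sigma)U^2(\tau)=sN\xi(R_0(\sigma,\tau))$, where $0\le s\le1$. Put

$$
X_s(\sigma,\tau)=U^1(\sigma)+U^2(\tau),
$$

so that $\Phi(X_s;\Sigma^2)=2f_N$. Set $\kappa=1/2000$.

The next lemma bounds the cost of a shifted overlap. Its proof compares a small perturbation with a change of temperature, in the spirit of [13].

**Lemma 2.** *Suppose that $v\ne0$, or that $v=0$ and $s=0$. Then for $0\le b\le1$,*

$$
\Phi\big(X_s;\{|R_v|\ge b\}\big)\le2f_N-\kappa\beta b^4+o(1).
$$

*Proof.* We may assume $b^2N\ge4$, since otherwise $b^4=o(1)$.

Let $v\neq0$. The edges $\{i,i+v\}$, indexed by $i\in\Gamma$, form disjoint cycles of length at least two. Removing one edge from each cycle splits them into two forests. By (C1) it suffices to treat one forest, with index set $B$ of size $n$, and the set

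$$
S_B=\Big\{\Big|\sum_{i\in B}y_i\Big|\ge\frac{bN}2\Big\},\qquad y_i=\sigma_i\tau_{i+v}.
$$

If $S_B$ is not empty, then $n\geq bN/2\ge\sqrt N$.

For $\zeta\in\{-1,1\}^B$ let $S_\zeta=\{|\zeta\cdot y|\ge bN/2\}$. Since $B$ is a forest, there are signs $\omega_i$ with $\omega_i\omega_{i+v}=\zeta_i$ on $B$. The gauge transformation $(\sigma,\tau)\mapsto(\omega\sigma,\omega\tau)$ preserves the law of $X_s$ and maps $S_B$ onto $S_\zeta$. Hence

$$
\Phi(X_s;S_\zeta)=\Phi(X_s;S_B). \tag{4}
$$

If $v=s=0$, we take $B=\Gamma$ and obtain (4) from the map $(\sigma,\tau)\mapsto(\zeta\sigma,\tau)$.

With new standard Gaussians $g_{ij}$, define

$$
W=N^{-1/2}\sum_{i,j\in B}g_{ij}y_iy_j.
$$

We bound $\Phi(X_s+\lambda W;\Sigma^2)$ from above and from below, for $\lambda\geq0$.

*From above.* For two pairs $(\sigma,\tau)$ and $(\sigma',\tau')$,

$$
\mathbb E(W-W')^2=\frac2N\big(n^2-(y\cdot y')^2\big)\le4(n-|y\cdot y'|)\le4N\big(2-|R_0(\sigma,\sigma')|-|R_0(\tau,\tau')|\big).
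$$

The last inequality follows by counting the sites at which $\sigma$ differs from $\pm\sigma'$ and $\tau$ from $\pm\tau'$. The squared increments of $U_Q$ are $2N(\xi(1)-\xi(R_0))\ge N(1-|R_0|)$. So the increments of $W$ are dominated by those of $2U^3(\sigma)+2U^4(\tau)$, where $U^3,U^4$ are new independent copies of $U_Q$.

We also have $f_N'\le N^{-1}\mathbb E\max U_Q\le2\sqrt{\log2}<1.7$. Therefore

$$
\Phi(X_s+\lambda W;\Sigma^2)\le2f_N\big(\beta\sqrt{1+4\lambda^2}\big)\le2f_N(\beta)+7\beta\lambda^2. \tag{5}
$$

*From below.* Let $\zeta$ maximize $\sum_{i\ne j}g_{ij}\zeta_i\zeta_j$, with its global sign chosen uniformly. By gauge symmetry, $\zeta$ is independent of the array $(g_{ij}\zeta_i\zeta_j)$. By permutation symmetry, the off-diagonal entries of this array have a common mean $m$.

Choosing the signs greedily, one after another, gives

$$
n(n-1)m\ge\sum_{k=1}^{n-1}2\sqrt{k/\pi}\ge\frac4{3\sqrt\pi}(n-1)^{3/2}.
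$$

Thus $m\ge1/(2\sqrt N)$. On $S_\zeta$ it follows that

$$
\mathbb E[W\mid\zeta]=\frac m{\sqrt N}\big((\zeta\cdot y)^2-n\big)\ge\frac{b^2N}8-\frac12.
$$

Restrict the partition function to $S_\zeta$, and apply Jensen's inequality conditionally on $\zeta$ and $X_s$. By (4),

$$
\Phi(X_s+\lambda W;\Sigma^2)\ge\Phi(X_s;S_B)+\beta\lambda\Big(\frac{b^2}8-\frac1{2N}\Big).
$$

Comparison with (5) at $\lambda=b^2/112$ gives $\Phi(X_s;S_B)\le2f_N-\beta b^4/1792+o(1)$. ∎

We also need an exponential form of disorder chaos. Results of this kind are due to Chen [14]. We give a short proof based on Chatterjee's log-convexity argument [15].

**Lemma 3.** *For each $t_0<1$ there is $\eta>0$ such that, for large $N$ and all $s\le t_0$,*

$$
\Phi\big(X_s;\{|R_0|\ge0.9\}\big)\le2f_N-\eta.
$$

*Proof.* Put $s_0=(\kappa/8)^2$. We may assume $t_0\geq s_0$ and write $t_0=s_0^\rho$ with $0<\rho\le1$.

On $\{|R_0|=b\}$, the covariance of $X_{s_0}$ exceeds that of $X_0$ by a nonnegative kernel with diagonal $2s_0N\xi(b)\le4s_0Nb^8$. Lemmas 1 and 2 give

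$$
\Phi(X_{s_0};\{|R_0|=b\})\le2f_N-\tfrac12\kappa\beta b^4+o(1).
$$

Now fix $b=2^{-1/\rho}$. By (C1) and (C2), there is $r>0$ with $\mathbb E\langle\mathbf 1_{|R_0|\ge b}\rangle_{s_0}\le e^{-rN}$ for large $N$. Take $k=\lfloor\alpha N\rfloor$, where $\alpha>0$ satisfies $b^{2\alpha}\ge e^{-r}$, and let $M(s)=\mathbb E\langle R_0^{2k}\rangle_s$. Then $M(s_0)\le2b^{2k}$.

Expanding the power gives

$$
M(s)=N^{-2k}\sum_{i_1,\dots,i_{2k}}\mathbb E\,\langle\sigma_{i_1}\cdots\sigma_{i_{2k}}\rangle_{U^1}\langle\sigma_{i_1}\cdots\sigma_{i_{2k}}\rangle_{U^2}.
$$

Each term is the correlation of one function evaluated at two $s$-correlated Gaussian vectors. Its Hermite expansion shows that $M(s)=\sum_ja_js^j$, with $a_j\ge0$ and $\sum_j a_j=M(1)\le1$. By Hölder's inequality, for $s\le t_0$,

$$
M(s)\le M(t_0)\le M(s_0)^\rho\le2\cdot2^{-2k}.
$$

Hence $\mathbb E\langle\mathbf 1_{|R_0|\ge0.9}\rangle_s\le2(1.8)^{-2k}$. Jensen's inequality for the logarithm completes the proof. ∎

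We now turn to the translation invariant system. Let $\mathcal A_\delta=\{A\le\delta\}$, with $\delta\le1/4$. The kernel $K_p=\sum_uR_u^p$ is a covariance, hence positive semidefinite, and $K_4(\sigma,\sigma)=1+A(\sigma)$. The Cauchy–Schwarz inequality gives

$$
\sum_uR_u(\sigma,\tau)^4\le\tfrac54\qquad\text{on }\mathcal A_\delta^2. \tag{6}
$$

Since $2(0.9)^4>5/4$, **at most one shift has $|R_u|>0.9$** on $\mathcal A_\delta^2$. Moreover, for every $\sigma$,

$$
\sum_{u\ne0}\xi(R_u(\sigma,\sigma))\le2\sum_{u\ne0}R_u(\sigma,\sigma)^8\le2A(\sigma)^2. \tag{7}
$$

Let $U_t=\sqrt t\,U+\sqrt{1-t}\,U_Q'$, where $U_Q'$ is an independent copy of $U_Q$. Its covariance is

$$
N\Big[\xi(R_0)+t\sum_{u\ne0}\xi(R_u)\Big].
$$

Put $Y_t(\sigma,\tau)=U_t(\sigma)+U_t(\tau)$. For a shift $w$, define

$$
b_w=\max_{u\ne w}|R_u(\sigma,\tau)|,\qquad X^w(\sigma,\tau)=X_s(\sigma,T_w\tau),
$$

where $s=1$ if $w=0$ and $s=t$ otherwise. Thus $X^w$ retains the correlation between the two replicas at the single shift $w$.

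**Lemma 4.** *Let $b\le0.9$ and $S\subset\mathcal A_\delta^2\cap\{b_w=b\}$. Then*

$$
\Phi(Y_t;S)\le\Phi(X^w;S)+\tfrac12\kappa\beta b^4+4\beta\delta, \tag{8}
$$

$$
\Phi(X^w;S)\le2f_N-\kappa\beta b^4+o(1). \tag{9}
$$

*Proof.* The covariance of $X^w$ is $N$ times

$$
\xi(R_0(\sigma,\sigma'))+\xi(R_0(\tau,\tau'))+s\,\xi(R_w(\sigma,\tau'))+s\,\xi(R_w(\sigma',\tau)).
$$

All these terms occur in the covariance of $Y_t$, and the remaining terms are nonnegative. For $|x|\le b$, admissibility gives

$$
\xi(x)\le\xi(0.9)(|x|/0.9)^{12}\le3.6\cdot10^{-9}\,b^8x^4.
$$

By (6) and (7), the remaining terms contribute to the diagonal at most $N$ times

$$
4\delta^2+2\sum_{u\ne w}\xi(R_u(\sigma,\tau))\le4\delta^2+9\cdot10^{-9}b^8\le(2\delta+10^{-4}b^4)^2.
$$

Lemma 1 gives (8).

Every pair in $S$ has $|R_{v}(\sigma,T_w\tau)|=b$ for some $v\ne0$. Lemma 2 and (C1) give (9). ∎

## IV. THE FREE ENERGY

We prove Theorem 1 and Theorem 2(a).

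**Upper bound.** Let $z_\sigma$ be independent standard Gaussians, with maximum $z_*$. By (7), the increments of $U$ are dominated by those of $U_Q(\sigma)+\sqrt{2N}A(\sigma)z_\sigma$. Since $A\le N$,

$$
A(\sigma)\big(\sqrt{2N}z_\sigma-3N\big)\le-NA(\sigma)+N\sqrt{2N}\,\big(z_*-\sqrt{2N}\big)_+.
$$

Also $\mathbb E(z_*-\sqrt{2N})_+\le(2/e)^N$. The comparison inequality, with weights $e^{-3\beta NA}$, therefore gives for every $S\subset\Sigma$

$$
\frac1N\,\mathbb E\log\sum_{\sigma\in S}e^{-\beta H(\sigma)}\le f_N-\beta\min_SA+o(1). \tag{10}
$$

**Lower bound.** We follow $U_t$ from $t=0$ to $t=1$. As in Talagrand's proof of the Parisi formula [6], we use two replicas to show that a small deficit of free energy cannot grow.

Take $\delta=N^{-1/2}$, write $\mathcal A=\mathcal A_\delta$, and set

$$
\Delta(t)=f_N-\Phi(U_t;\mathcal A).
$$

We first check that $\Delta(0)\to0$. For uniform $\sigma$ and $u\ne0$, the forest decomposition in Lemma 2 writes $NR_u(\sigma,\sigma)$ as the sum of two sums of independent signs. Its fourth moment is thus at most $48N^2$, and the mean of $A$ is at most $48/N$. Hence $|\mathcal A|/2^N\to1$. By gauge symmetry, this ratio is the mean Gibbs weight of $\mathcal A$ for $H_Q$. Now (C2) implies $\Delta(0)\to0$.

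By (3) and (6),

$$
\Delta'(t)\le\frac{\beta^2}2\,\mathbb E\Big\langle\sum_{u\ne0}\xi(R_u(\sigma,\tau))\Big\rangle_t\le2\beta^2\,\mathbb E\langle b_0^8\rangle_t, \tag{11}
$$

where the Gibbs measure is restricted to $\mathcal A$.

Fix $t_0<1$ and take $\eta$ from Lemma 3. Choose $\varepsilon>0$ so small that $\theta=\kappa\beta\varepsilon^4/8$ satisfies

$$
8\theta\le\eta,\qquad2\beta^2\varepsilon^8<\theta.
$$

We claim that, uniformly for $t\le t_0$,

$$
\Phi\big(Y_t;\mathcal A^2\cap\{b_0\ge\varepsilon\}\big)\le2f_N-4\theta+o(1). \tag{12}
$$

Overlaps take $O(N)$ values, so by (C1) it is enough to consider two kinds of sets.

- Suppose $b_0=b\in[\varepsilon,0.9]$. Lemma 4 with $w=0$ gives the bound $2f_N-\frac12\kappa\beta b^4+o(1)$.
- Suppose $|R_w|>0.9$ for a given $w\ne0$, and $b_w=b$. Then $b\le0.9$ by (6). Lemma 3 and (9) give $\Phi(X^w;S)\le2f_N-\max(\eta,\kappa\beta b^4)+o(1)$. By (8), passing to $Y_t$ adds at most half of this maximum, plus $o(1)$. The resulting bound is $2f_N-\eta/2+o(1)$.

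This proves (12).

Whenever $\Delta(t)\le\theta$, we have $\Phi(Y_t;\mathcal A^2)=2f_N-2\Delta(t)\ge2f_N-2\theta$. Then (12) and (C2) show that $\{b_0\ge\varepsilon\}$ has exponentially small mean weight. By (11),

$$
\Delta'(t)\le2\beta^2\varepsilon^8+o(1)\qquad\text{whenever }t\le t_0\text{ and }\Delta(t)\le\theta.
$$

Since $\Delta(0)\to0$ and $2\beta^2\varepsilon^8<\theta$, for large $N$ the continuous function $\Delta$ cannot reach $\theta$ on $[0,t_0]$. On $[t_0,1]$ we use only $\Delta'\le2\beta^2$. Therefore

$$
\limsup_N\Delta(1)\le2\beta^2\varepsilon^8+2\beta^2(1-t_0).
$$

Let $\varepsilon\to0$ and then $t_0\to1$. On $\mathcal A$ the term $3NA$ is at most $3\sqrt N$. Together with (10) and (P1), this proves

$$
\frac1N\,\mathbb E\log\sum_{\sigma\in S}e^{-\beta H(\sigma)}\longrightarrow\mathcal P(\beta,\xi)\qquad\text{whenever }\mathcal A\subset S\subset\Sigma. \tag{13}
$$

**Concentration.** By (7), $U(\sigma)$ has variance at most $2N(1+A(\sigma)^2)$. A union bound shows that, with probability at least $1-(2/e)^N$,

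$$
U(\sigma)\le2N(1+A(\sigma))\qquad\text{for all }\sigma.
$$

On this event the configurations with $A>3$ contribute at most $2^Ne^{-\beta N}$ to $Z$. This is negligible, because $\mathcal P\ge\log2$.

On $\{A\le3\}$ the variance is at most $20N$, so Gaussian concentration applies. With (13), it gives the exponential deviation bound in Theorem 1. With (10) for $S=\{\delta<A\le3\}$ and (C2), it gives Theorem 2(a).

The second moment of $\log Z$ grows at most polynomially in $N$. Consequently, for each $y>0$,

$$
\mathbb E\Big[\big|N^{-1}\log Z-\mathcal P\big|\,\mathbf 1_{|N^{-1}\log Z-\mathcal P|>y}\Big]\quad\text{is exponentially small.} \tag{14}
$$

Convergence in $L^1$ and almost surely follows. Finally, $-\min H/N$ differs from $(\beta N)^{-1}\log Z$ by at most $\beta^{-1}\log2$, and the same holds for $H_Q$. Letting $\beta\to\infty$ proves the statement about ground states. ∎

## V. ULTRAMETRICITY AND STOCHASTIC STABILITY

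**Proof of Theorem 2(b).** Fix a small $\varepsilon>0$ and put $\delta=\kappa\varepsilon^4/16$. For a pair in $\mathcal A_\delta^2$, let $w$ be a shift that maximizes $|R_w|$. Then $b_w=Q'\le0.9$. Lemma 4 at $t=1$ and (C1) give

$$
\Phi\big(Y_1;\mathcal A_\delta^2\cap\{Q'\ge\varepsilon\}\big)\le2f_N-\tfrac14\kappa\beta\varepsilon^4+o(1).
$$

Including the term $3NA$ can only lower the left side. By (13), the corresponding quantity on all of $\mathcal A_\delta^2$ tends to $2\mathcal P$. Part (a) and (C2) now prove (b). ∎

**Proof of Theorem 2(c).** We adapt Panchenko's derivation of the Ghirlanda–Guerra identities from differentiability [16]. By (a), we may condition the Gibbs measure on $\mathcal A_{1/4}$. There $0\le K_p\le5/4$. By (a), (b) and (6), for $p\ge12$ we have, in probability,

$$
K_p(\sigma,\sigma)\to1,\qquad K_p(\sigma,\tau)-Q(\sigma,\tau)^p\to0. \tag{15}
$$

Write $U=\sum_p\gamma_pV_p$, where $V_p$ has covariance $NK_p$. The average $\langle e^{\beta yV_p}\rangle$ is the ratio of the restricted partition functions at $\gamma_p+y$ and at $\gamma_p$. For small $|y|$ both mixtures are admissible. By (13) and concentration,

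$$
N^{-1}\log\langle e^{\beta yV_p}\rangle\longrightarrow\mathcal P|_{\gamma_p+y}-\mathcal P|_{\gamma_p}
$$

in probability. The exponential Markov inequality and (P2) then give

$$
V_p(\sigma)/N\longrightarrow\beta\gamma_p(1-\mu_p).
$$

This also holds in $L^1$, since $\mathbb E\max_{\mathcal A_{1/4}}(V_p/N)^2$ is bounded.

For a bounded function $h$ of $n$ replicas, Gaussian integration by parts gives

$$
\frac1N\,\mathbb E\langle hV_p(\sigma^1)\rangle=\beta\gamma_p\,\mathbb E\Big\langle h\Big(\sum_{l=1}^nK_p(\sigma^1,\sigma^l)-nK_p(\sigma^1,\sigma^{n+1})\Big)\Big\rangle.
$$

Insert the limit of $V_p/N$, use (15), and divide by $\beta\gamma_p$. We obtain (2) for $\psi(q)=q^p$, up to an error that tends to zero. The case $n=1$, $h=1$ gives $\mathbb E\langle Q^p\rangle\to\mu_p$. ∎

**Proof of Theorem 2(d).** For generic $\xi$, the constants and the powers $q^p$ with $\gamma_p\ne0$ span a dense subspace of $C[0,1]$, by Müntz's theorem. Every subsequential limit of the overlap array therefore satisfies (2) for all continuous $\psi$. By (15), its entrywise twelfth power is a limit of the positive semidefinite arrays $K_{12}(\sigma^l,\sigma^{l'})$. Thus (P3) applies and identifies the limit. ∎

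**Proof of Theorem 3.** Averaged over both sets of couplings, the perturbed system is the model (1) with mixture $\xi(x)+\varepsilon x^p$. This mixture is admissible for small $\varepsilon$.

Apply (14) to it. Markov's inequality and the Borel–Cantelli lemma show that, almost surely,

$$
\varphi_N(\varepsilon)\to\varphi(\varepsilon)=\mathcal P(\beta,\xi+\varepsilon x^p)
$$

for all small rational $\varepsilon\geq0$. Each $\varphi_N$ is nondecreasing and $\varphi$ is continuous, so the convergence holds for all small $\varepsilon\geq0$. The perturbation replaces $\gamma_p^2$ by $\gamma_p^2+\varepsilon$. Hence (P2) gives differentiability and $\varphi'(0)=\beta^2(1-\mu_p)/2$.

At finite $N$,

$$
\varphi_N'(0)=\frac{\beta^2}2\big\langle K_p(\sigma,\sigma)-K_p(\sigma,\tau)\big\rangle.
$$

These random variables are independent for different $N$. Their moments of every order are bounded, by (6), Theorem 2(a) and $K_p\le N$. By (15) and Theorem 2(c), their means tend to $\varphi'(0)$. The strong law of large numbers gives the Cesàro limit.

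For generic $\xi$, apply the same law of large numbers to a countable convergence-determining family of bounded continuous functions of the overlap array. Theorem 2(d) then gives the Cesàro convergence of its Gibbs law.

Finally, (2) with $n=2$ and $n=3$ yields

$$
\lim\mathbb E\langle Q_{12}^pQ_{34}^p\rangle=\tfrac13\mu_{2p}+\tfrac23\mu_p^2.
$$

Therefore

$$
\operatorname{Var}\varphi_N'(0)\longrightarrow\frac{\beta^4}{12}\big(\mu_{2p}-\mu_p^2\big),
$$

which is positive unless $\mu$ is a point mass. By the zero–one law, a sequence of independent variables converges either with probability zero, or almost surely to a constant. The second case would force the variances to vanish, since the fourth moments are bounded. ∎

## VI. CONCLUSIONS

The translation invariant Hamiltonians (1) have the free energy of a disordered spin glass at all temperatures. At low temperature two equilibrium configurations overlap, with positive probability, at one relative shift, although neither has any periodicity. For generic mixtures these overlaps form the ultrametric hierarchy predicted by the replica method. The fluctuations that a spin glass shows from sample to sample appear here, in one fixed sequence of systems, as the size varies.

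Three questions remain open.

- Large $p$ enters through Lemma 4, where a crude bound on the gain must be smaller than the cost. We expect Theorem 1 to hold for all even $p\ge4$ with a suitable autocorrelation term, but we have not proved it.
- For pure models we identify only the $p$-th moment of the overlap. For $H_Q$ the whole distribution is known [17].
- Our interactions have infinite range and generic coefficients. Finite range interactions, and couplings given by a closed formula, will require further ideas.
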